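\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\numberwithin{lemma}{section}
\numberwithin{claim}{section}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fin}{\hfill$\Box$\medskip}

\begin{document}

\title{Soliton resolution near the ground state mass\\ for the critical gKdV equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper is about the $L^2$ critical generalized Korteweg--de Vries equation
\[
\pa_t u+\pa_x(\pa_x^2u+3u^5)=0
\]
and its unstable ground state $Q$. Martel, Merle and Rapha\"el described the flow near $Q$, for $H^1$ data decaying on the right, until the solution leaves a neighborhood of the solitons. They also constructed the blow up solution $S$ of minimal mass. They left open the behavior of solutions after the exit time, and that of $S$ in its global time direction.

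We first prove soliton resolution for all $L^2$ data with $\|u_0\|_{L^2}\le\|Q\|_{L^2}+\alpha_0$. At the end of its lifespan, finite or not, the solution is the sum of a free Airy wave, at most one modulated soliton, and a term tending to zero in $L^2$. Moreover, a solution which starts near the solitons and leaves them scatters.

We then classify the $H^1$ solutions with the mass of $Q$. Up to symmetries, they are the soliton, the solution $S$, and solutions scattering in both time directions. The solution $S$ scatters in its global direction.

The main tool is a new monotonicity formula, written in terms of the cumulative mass and energy of the solution, whose constants are uniform up to the mass of $Q$.
\end{abstract}

\section{Introduction}
We study real solutions of the $L^2$ critical generalized Korteweg--de Vries (gKdV) equation
\begin{equation}\label{kdv}
\pa_t u+\pa_x(\pa_x^2u+3u^5)=0,\qquad u(0)=u_0\in L^2(\mathbb R).
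\end{equation}
The factor $3$ simplifies the formulas, and disappears if $u$ is multiplied by $3^{1/4}$. By Kenig, Ponce and Vega \cite{KPV}, there is a unique maximal solution, on an interval $(T_-,T_+)$. The mass and, for $H^1$ data, the energy
\[
M(u)=\int u^2,\qquad E(u)=\int (u_x^2-u^6)
\]
are conserved. The symmetries are the translations, the $L^2$ scaling, $u\mapsto-u$ and $(t,x)\mapsto(-t,-x)$. We say that $u$ \emph{scatters forward} if $T_+=+\infty$ and $e^{t\pa_x^3}u(t)$ converges in $L^2$ as $t\to+\infty$.

The function $Q(x)=\cosh^{-1/2}(2x)$ has mass $\frac\pi2$, and $Q(x-t)$ solves \eqref{kdv}. Its images by the symmetries are called solitons. Set
\[
Q_{\lambda,\rho}(x)=\lambda^{-\frac12}Q\Big(\frac{x-\rho}\lambda\Big),\qquad d(f)=\inf_{\pm,\lambda,\rho}\|f\mp Q_{\lambda,\rho}\|_{L^2}.
\]
By Weinstein \cite{We},
\begin{equation}\label{GN}
\int f^6\le\Big(\frac{M(f)}{M(Q)}\Big)^2\int f_x^2,
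\end{equation}
with equality only for the multiples of the $Q_{\lambda,\rho}$. Hence $H^1$ solutions with $M(u)<M(Q)$ are global. Blow up occurs slightly above this mass, as first shown by Merle \cite{Me01}. The following results give the most precise known picture near $Q$.

\smallskip
\noindent\textbf{Dynamics near the soliton (Martel, Merle and Rapha\"el \cite{MMR1}, \cite{MMR2})}
\begin{enumerate}
\item \textit{Let $0<\alpha\ll\alpha^*\ll1$, $\|u_0-Q\|_{H^1}<\alpha$ and $\int_{x>0}x^{10}(u_0-Q)^2<1$. Then $u$ blows up in finite time (Blow up), or converges locally to a soliton (Soliton), or satisfies $d(u(t))\ge\alpha^*$ at some time $t>0$ (Exit).}
\item \textit{There is a solution $S\in C((0,+\infty),H^1)$ with $M(S)=M(Q)$ which blows up as $t\downarrow0$. Every $H^1$ solution of mass $M(Q)$ which blows up in finite time equals $S$ up to symmetries.}
\end{enumerate}

It is conjectured in \cite{MMR2} that $S$ scatters as $t\to+\infty$ and that (Exit) means scattering. These questions cannot be decided by an analysis near $Q$. We answer both, as part of a description of all solutions with mass at most slightly above $M(Q)$.

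\subsection{Soliton resolution}
Our main result requires no regularity, no decay, and no closeness to a soliton.

\begin{theorem}\label{TH1}
There exists $\alpha_0>0$ such that for any $u_0\in L^2$ with $\|u_0\|_{L^2}\le\|Q\|_{L^2}+\alpha_0$, one of the following holds.
\begin{enumerate}
\item Scattering. The solution scatters forward.
\item Soliton and radiation. There exist a sign, functions $\lambda(t)>0$ and $\rho(t)$, and $u_+\in L^2$ with $M(u_+)=M(u_0)-M(Q)$, such that
\begin{equation}\label{res}
\lim_{t\uparrow T_+}\big\|u(t)\mp Q_{\lambda(t),\rho(t)}-e^{-t\pa_x^3}u_+\big\|_{L^2}=0 .
\end{equation}
\end{enumerate}
\end{theorem}

In the second case $T_+$ may be finite or infinite. We make no claim on $\lambda(t)$, for which many behaviors are known to occur, see \cite{MMR3} and \cite{MP}.

\begin{theorem}\label{TH2}
For every $\alpha^*>0$ there exists $\alpha>0$ with the following property. If $u_0\in L^2$, $d(u_0)\le\alpha$, and $d(u(t_1))\ge\alpha^*$ for some $t_1\in(0,T_+)$, then $u$ scatters forward.
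\end{theorem}

Thus the three regimes of \cite{MMR1} are blow up, convergence to a soliton, and scattering. The threshold manifold of \cite{MMNR} separates blow up from scattering. Theorem \ref{TH2} is a one-pass theorem in the sense of Nakanishi and Schlag \cite{NS}, for a soliton without unstable eigenvalue.

Below the mass of $Q$, Theorem \ref{TH1} reduces to the scattering conjecture formulated by Killip, Kwon, Shao and Visan \cite{KKSV}, which is an intermediate step here. They reduced it to the nonexistence of almost periodic solutions. Dodson \cite{D17} proved scattering for the defocusing equation, using a monotonicity formula of Tao \cite{Tao1}. For \eqref{kdv}, Dodson and Gavrus \cite{DG} showed that a solution with $M(u)<M(Q)$ cannot stay close to the solitons. They also pointed out that no analogue of Tao's formula was available.

\subsection{Solutions with the mass of the ground state}

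\begin{theorem}\label{TH3}
The solution $S$ scatters as $t\to+\infty$. Moreover, let $u_0\in H^1$ with $M(u_0)=M(Q)$. Then $u$ scatters in both time directions, or is a soliton, or equals $S$ up to symmetries.
\end{theorem}

In particular, no $H^1$ solution of this mass blows up in infinite time. For the mass critical Schr\"odinger equation, the corresponding results are due to Merle \cite{Me93} and Dodson \cite{D24}. In that case the minimal blow up solution is explicit, thanks to the pseudoconformal symmetry, and its scattering is immediate. Equation \eqref{kdv} has no such symmetry.

\medskip

The three theorems rest on one rigidity statement: an $L^2$ solution of mass at most $M(Q)$ which scatters in neither time direction is a soliton (Proposition \ref{RIG}). Its proof has two ingredients.

$\bullet$ The first is global. We write the energy as $\int z^2$, for a nonlinear derivative $z$ of $u$, and we compare the cumulative energy with the cumulative mass. After scaling, their difference is $D=\int_{-\infty}^x(z^2-u^2)$. Up to a local term, Tao's functional is $\int D\,dx$. We replace $D$ by a nonlinear function of $D$ and of the cumulative mass. The resulting formula is uniform up to the mass of $Q$, so that it applies to solutions which come arbitrarily close to the solitons infinitely many times.

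$\bullet$ The second is local. For subcritical powers, Martel and Merle \cite{MMref} derived refined asymptotics from a localized virial estimate, which makes the local norm of the remainder square integrable in time. They combined it with monotonicity arguments and an $L^1$ type functional. We use the same tools, with the virial form of \cite{MMjmpa}, to prove such an integrated estimate for $L^2$ solutions of \eqref{kdv}. It also gives the scattering of the remainder in \eqref{res}, in the spirit of Tao \cite{Tao2} and Koch and Marzuola \cite{KM} for the quartic equation.

Section 2 contains the monotonicity formula and Section 3 the analysis near $Q$. Rigidity is proved in Section 4 and the theorems in Section 5. An elementary positivity claim is checked in the Appendix.

\section{A monotonicity formula}
Let $u$ be an $H^\infty$ solution with $M=M(u)<\frac\pi2$. Define
\begin{equation}\label{defm}
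\begin{gathered}
m=\tfrac12\big(\tfrac\pi2-M\big)+\int_{-\infty}^xu^2,\qquad \bar m=\min\big(m,\tfrac\pi2-m\big),\\
h=\cot 2m,\qquad z=u_x-hu^3,\qquad n=\int_{-\infty}^xz^2 .
\end{gathered}
\end{equation}
In this section a prime denotes a derivative in $m$. Since $h'=-2(1+h^2)$,
\begin{equation}\label{bog}
z^2=u_x^2-u^6-\tfrac12(hu^4)_x,\qquad \big((1+h^2)u^4\big)_x=4(1+h^2)u^3z .
\end{equation}
In particular $E(u)=\int z^2$, a factorization of Bogomol'nyi type. Let $W=u_{xx}+3u^5$, so that $W=z_x+3hu^2z+(1+h^2)u^5$. The local conservation laws are
\begin{equation}\label{laws}
(u^2)_t=-(2uu_{xx}-u_x^2+5u^6)_x,\qquad (u_x^2-u^6)_t=(W^2-2u_xW_x)_x .
\end{equation}
Together with \eqref{bog}, they give
\begin{equation}\label{mn}
\begin{split}
m_t&=-2uz_x-4hu^3z+z^2-(1+h^2)u^6,\\
n_t&=-(z^2)_{xx}+3z_x^2+3u^4z^2-12huz^3 .
\end{split}
\end{equation}

\begin{proposition}[Monotonicity formula]\label{MONO}
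There exists $c_0>0$ with the following property. For every $\epsilon>0$, there are functions $\Phi(m,D)$, $J(m,D,u,z)$ and $\mathfrak e(m)\ge0$, independent of the solution and of its mass, with $\int_0^{\pi/2}\mathfrak e\le\epsilon$, such that the following holds. Let $D=n-m+D_0$, where $D_0$ is a constant, and let $\chi=\pa_D\Phi$. In any region where
\begin{equation}\label{region}
-m\le D\le\tfrac\pi2-m,
\end{equation}
we have almost everywhere
\begin{equation}\label{mono}
\pa_t\Phi+\pa_x^2(\chi z^2)+\pa_xJ\ge c_0\,u^4z^2-u^2\mathfrak e(m),
\end{equation}
\begin{equation}\label{bounds}
|\Phi|\le C_\epsilon\,\bar m|D|^{\frac12},\qquad|\chi|\le C_\epsilon,\qquad
|J|\le C_\epsilon\Big(|D|+|uz|+\frac{u^4}{\bar m}+\frac{u^2z^2}{\sqrt{\bar m}}\Big).
\end{equation}
\end{proposition}

\noindent\emph{Proof of Proposition \ref{MONO}.} The notation introduced in this proof is used only here and in the Appendix. All terms of \eqref{mono} vanish almost everywhere on $\{u=0\}$, so we work where $u\ne0$.

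\medskip
\noindent\emph{Step 1.} Definition of $\Phi$. Let
\[
k=4\cdot10^{-4},\qquad \alpha_*=\frac k{1+k}.
\]
Let $\alpha(m)\in[\alpha_*,\frac12]$ be a smooth function, symmetric about $\frac\pi4$, to be chosen in Step 4. Set
\[
g=(1-\alpha)h,\qquad e=\alpha h,\qquad \Lambda=-\tfrac12g'-g^2,\qquad \eta'=2e\eta,\quad\eta(\tfrac\pi4)=1.
\]
Then $(\sin2m)^{1/2}\le\eta\le(\sin2m)^{\alpha_*}$ and
\begin{equation}\label{ge}
g'=-2(g^2+\Lambda),\qquad e'=2(\Lambda-1)-4eg-2e^2 .
\end{equation}
By \eqref{region}, $1+2hD\ge1-2|D|\cot(2|D|)\ge\frac43D^2$. Thus we may define $\omega>0$ by
\begin{equation}\label{omega}
\omega^2=1+2gD\ge\alpha+\tfrac43(1-\alpha)D^2,
\end{equation}
and set
\[
\phi=\frac{2D}{1+\omega},\qquad \Phi=\eta\phi .
\]
Note that $\omega=1+g\phi$, $D=\phi+\frac g2\phi^2$ and $\chi=\eta/\omega$. We also set
\[
w=uz,\qquad\theta=\frac\phi\omega,\qquad\sigma=\frac w\omega,\qquad\psi=\phi-\sigma,\qquad P=\frac{\psi_x}{u^2}-2g\psi .
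\]
For a function $f(m,n,\psi)$, write $\dot f=\pa_mf+(P+2g\psi)\pa_\psi f$. Let $\pa_\phi=\omega\pa_n$ be the derivative in $\phi$ at fixed $(m,\psi)$. Then
\begin{equation}\label{dots}
f_x=u^2\dot f+\frac{z^2}\omega\pa_\phi f,\qquad\dot\phi=\omega-2+\Lambda\theta\phi,\qquad\dot\omega=-g\omega-\Lambda\theta(1+\omega).
\end{equation}

\noindent\emph{Step 2.} An exact identity. Define
\begin{align*}
\Xi={}&g\omega\sigma^2+4\omega(1-2\omega)\sigma+3\omega^2\phi+e\big[2\omega\psi^2+6(1+\omega)\phi\psi-(1+4\omega)\phi^2\big],\\
\cF_0={}&3\omega P^2+2P\big[2\Lambda\theta(\sigma-\omega\psi)-3e(\phi+\omega\psi)\big]
+\Lambda\big[(2+\omega^{-1})\sigma^2-2\sigma\psi-(4+3\omega)\psi^2\big]\\
&+\frac{\Lambda^2\theta^2}\omega(\sigma-\omega\psi)^2+2e\Lambda\theta(\sigma^2+\omega\psi^2)-2\phi^2+12\phi\psi+8\omega\psi^2 .
\end{align*}

\begin{lemma}\label{ID}
Let $\Psi(m,n,\psi)$ be $C^1$. Set $J=(1+h^2)u^4\Phi-\chi_mw^2+\eta(\Psi-\Xi)$ and $\cF=\cF_0+\dot\Psi+2e\Psi$. Then
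\begin{equation}\label{id}
\pa_t\Phi+\pa_x^2(\chi z^2)+\pa_xJ=\eta u^2\cF+\frac\eta\omega z^2\,\pa_\phi\big[\Lambda(\theta\sigma^2+\phi\psi^2)+\Psi\big].
\end{equation}
Here the subscripts $m$, $n$ denote partial derivatives in the variables $(m,n)$.
\end{lemma}

\noindent\emph{Proof of Lemma \ref{ID}.} Since $\chi^{-2}$ is affine in $n$, we have $\chi\chi_{nn}=3\chi_n^2$. Define $q$ by $uq=z_x+\chi_nz^3/\chi$. From \eqref{bog} and \eqref{mn},
\[
\pa_t\Phi+\pa_x^2(\chi z^2)+\pa_x\big((1+h^2)u^4\Phi-\chi_mw^2\big)=u^2\mathcal G_0+z^2\mathcal G_1,
\]
where
\begin{align*}
\mathcal G_0&=3\chi q^2+2(\chi_mw-\Phi_m)q+(4+h^2)\chi w^2+4\big((1+h^2)\Phi-h\Phi_m\big)w,\\
\mathcal G_1&=(\chi_{mn}-2\chi_m\chi_n/\chi)w^2+(2\Phi_m\chi_n/\chi-12h\chi)w+\Phi_m .
\end{align*}
By \eqref{dots} and $w_x=uz_x+z^2+hu^2w$,
\begin{gather*}
\Phi_m=\eta(2e\phi+\dot\phi),\qquad\chi_m=\chi(2e-\dot\omega/\omega),\qquad\chi_n=-g\chi/\omega^2,\\
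q=\dot w-hw=-\omega(P+\omega+e\sigma)-\Lambda\theta(\sigma-\omega\psi).
\end{gather*}
We substitute these expressions, with $h=g+e$ and \eqref{ge}, and find
\begin{align*}
\omega\mathcal G_1/\eta&=(g^2+2eg+\Lambda+\Lambda\omega^{-2})\sigma^2+(\omega-2g\sigma)(2e\phi+\dot\phi)-12h\omega\sigma\\
&=\pa_\phi\big[\Xi+\Lambda(\theta\sigma^2+\phi\psi^2)\big],\\
\mathcal G_0/\eta&=\cF_0+\dot\Xi+2e\Xi .
\end{align*}
These are identities between rational functions of $g,e,\Lambda,\phi,\psi,P$, obtained by expanding both sides. We conclude by applying \eqref{dots} to $\eta(\Psi-\Xi)$. \fin

\noindent\emph{Step 3.} Positivity where $\alpha\equiv\alpha_*$. Let
\[
\tau=(1-\omega)_+,\qquad\gamma=\tfrac3{20}\tau^2,\qquad\mu=\tfrac45\tau^2,
\]
and choose for $\Psi$ the function
\[
\Psi_1=3e(1+4\omega)\psi^2+\Lambda\big(\phi\psi^2+\gamma\theta\sigma^2+\mu\phi\sigma\psi\big).
\]
Here $e=kg$ and $\Lambda=1-\alpha_*+kg^2$. We have $\pa_\phi(e\omega)=eg\ge0$, $\phi\pa_\phi\gamma=2\gamma$ and $\phi\pa_\phi\mu=2\mu$. Hence the $\phi$-derivative in \eqref{id} is at least
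\[
\Lambda\Big[(1+\gamma)\frac{\sigma^2}{\omega^2}+2(1+\gamma+2\mu\omega)\frac\sigma\omega\psi+(2+\mu)\psi^2\Big].
\]
This is nonnegative, because $(1+\gamma+2\mu\omega)^2\le1.39^2<2$.

To compute $\cF$, set
\[
y=\omega\psi,\qquad X=\omega P,\qquad U=\Lambda\theta^2,\qquad\beta=kg^2/\Lambda\in[0,1],\qquad\nu=\omega^{-1}-1 .
\]
Then $1/\Lambda=(1+k)(1-\beta)$, $e\theta=-k\nu$ and $U\beta=k\nu^2$. From \eqref{ge} and \eqref{dots},
\begin{align*}
\omega(\phi\psi^2)^{\displaystyle\cdot}&=2\theta Xy+(5-6\omega^{-1}+U)y^2,\\
\omega(\theta\sigma^2)^{\displaystyle\cdot}&=-2\theta X\sigma+\big(4\omega-7+(1+4\omega)U\big)\sigma^2+2(U-1)\sigma y,\\
\omega(\phi\sigma\psi)^{\displaystyle\cdot}&=\theta X(\omega\sigma-y)+(4\omega-6+2\omega U)\sigma y+(U-1)y^2,\\
\theta\dot\omega&=1-\omega-(1+\omega)U,\qquad\phi(\Lambda'/\Lambda+2e)=(1-\omega)(4\beta+2k).
\end{align*}
Write $[a,b,c]$ for the form $a\sigma^2+b\sigma y+cy^2$. Let $p_1=2-\gamma+\frac12\mu\omega$, $p_2=1+\frac12\mu$ and $\ell=p_1\sigma-p_2y$. Completing the square in $X$, we obtain
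\begin{equation}\label{square}
\omega\cF=3\Big(X+\tfrac13\Lambda\theta\ell+e(3y-\sigma)\Big)^2+\Lambda\mathsf Q,\qquad
\mathsf Q=\mathsf A_0+\tfrac U3\mathsf A_1+\beta\mathsf B+k\mathsf C,
\end{equation}
where
\begin{align*}
\mathsf A_0&=\big[1-\gamma(7-2\omega),\ 6-2\gamma-\mu(6-2\omega),\ 10-\mu\big],\\
\mathsf A_1&=\big[3+\tfrac9{20}\tau(1+5\omega-2\omega^2),\ -6+6\gamma+\tfrac{48}5\omega\tau,\ 6+3\mu\big]-\ell^2,\\
\mathsf B&=\big[2\omega+4\tau\gamma,\ -8+4\tau\mu,\ 0\big],\\
\mathsf C&=\big[-2+(2\omega-3)\beta+2\tau\gamma-2\nu p_1,\ \ 8+10\beta+2\tau\mu+\nu(6p_1+2p_2),\\
&\qquad(1-\beta)(4\nu-12)+12\nu(\nu+2)-6\nu p_2-27\beta\big].
\end{align*}

\begin{claim}\label{POS}
Under \eqref{region}, $\mathsf Q\ge c(\sigma^2+y^2)$ for an absolute constant $c>0$.
\end{claim}

The proof is in the Appendix. Since $\Lambda\sim1+h^2$ and $|\Lambda\theta|+|e|\le C\sqrt\Lambda$, we deduce
\begin{equation}\label{F1}
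\cF\ge c\,\omega P^2+c(1+h^2)\big(\omega^{-1}\sigma^2+\omega\psi^2\big).
\end{equation}

\noindent\emph{Step 4.} The two ends. The bounds \eqref{bounds} require that $\alpha\to\frac12$ as $\bar m\to0$. Fix a smooth nondecreasing function $\mathsf a(r)$, equal to $\alpha_*$ for $r\le1$ and to $\frac12-\exp(-r)$ for $r\ge2$. Fix a smooth $\zeta(r)\in[0,1]$, equal to $1$ for $r\le0$ and to $0$ for $r\ge1$. With $r=\varsigma\log(m_1/\bar m)$, we choose
\[
\alpha=\mathsf a(r),\qquad\Psi=\zeta(r)\Psi_1+(1-\zeta(r))\Psi_2,\qquad\Psi_2=5e\omega\psi^2 .
\]
Here $\varsigma\in(0,\alpha_*)$ is a small absolute constant, and $m_1$ is then taken small. The constants below do not depend on $\varsigma$ or $m_1$.

Step 3 covers $\bar m\ge m_1$, so let $\bar m\le m_1$. Set $H=h(g-e)=(1-2\alpha)h^2$. For $m_1$ small, we have $1\le\varsigma H$ and
\[
|\Lambda-eg|=|1-\alpha+\tfrac12\alpha'h|\le C\varsigma H .
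\]
In particular $\Lambda>0$. We also have
\[
\pa_\phi(\theta\sigma^2+\phi\psi^2)=(\sigma/\omega+\psi)^2+2\sigma^2/\omega,\qquad\pa_\phi\Psi_2\ge0 .
\]
With Step 3, this shows that the last term of \eqref{id} is nonnegative.

Consider first $\cF$ for $\Psi=\Psi_2$. In the expression of $\cF_0$, write $\sigma=\phi-\psi$ and replace $\Lambda$ by $eg$. Using $g\theta=1-\omega^{-1}$, we get
\begin{align*}
\cF={}&3\omega\Big(P+\frac{2e\psi}{3\omega^2}\Big)^2+\Big[2\omega e(g-e)+\frac{eh}\omega\Big(1-\frac\alpha{3\omega^2}\Big)\Big]\psi^2\\
&+O\big(\varsigma\omega(P^2+H\psi^2)\big)+O\big(|hP\phi|+h^2|\phi\psi|+h^2\phi^2\big).
\end{align*}
Now $\omega^2\ge\alpha$, and $\omega H+h^2/\omega\ge h^2\sqrt{1-2\alpha}$. Thus, for $\varsigma$ small,
\begin{equation}\label{F2}
\cF\ge c\big(\omega H+\omega^{-1}h^2\big)\psi^2-C(1-2\alpha)^{-\frac12}h^2\phi^2 .
\end{equation}
Where $0\le r\le1$, we have $\alpha=\alpha_*$, and the derivative of $\zeta$ contributes $O(\varsigma h^2(\omega\psi^2+\phi^2))$. By \eqref{F1}, the bound \eqref{F2} therefore holds for our choice of $\Psi$ on the whole set $\bar m\le m_1$.

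We have $h^2\phi^2\le C\omega^2\le C/\bar m$, and $\eta(1+h^2)\omega^{-3}\ge c$. Hence \eqref{F1} and \eqref{F2} give
\[
\eta\cF\ge c_0w^2-\mathfrak e(m),\qquad\mathfrak e=C\,\bar m^{\alpha_*/2-1}\mathbf 1_{\bar m\le m_1}.
\]
This proves \eqref{mono}, with $\int\mathfrak e\le\epsilon$ when $m_1$ is small.

Finally, $\int(\frac12-\alpha)\bar m^{-1}dm<\infty$, so that $\eta\le C_\epsilon\sqrt{\bar m}$, $\eta\omega\le C_\epsilon$ and $|\chi_m|\le C_\epsilon\bar m^{-1/2}$. From \eqref{region} and the definitions,
\[
|\phi|\le C\sqrt{\bar m|D|},\quad\omega|\phi|\le2|D|,\quad
|\Xi|+|\Psi|\le C\frac\omega{\bar m}(\sigma^2+\phi^2)+C\omega^2(|\sigma|+|\phi|).
\]
The bounds \eqref{bounds} follow. \fin

\section{Asymptotics around the soliton}
We first recall the Cauchy theory, see \cite{KPV} and \cite[Sections 1--3]{KKSV}. For a time interval $I$, let $\|u\|_{S(I)}=\|u\|_{L^5_xL^{10}_t}$ and
\[
\|u\|_{Z(I)}=\|u\|_{S(I)}+\|u\|_{L^\infty_tL^2_x}+\|u_x\|_{L^\infty_xL^2_t}+\||\pa_x|^{-\frac14}u\|_{L^4_xL^\infty_t}+\||\pa_x|^{\frac16}u\|_{L^6_{t,x}} .
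\]
If $u_t+u_{xxx}=F_x+G$, then for any $t_0\in I$,
\begin{equation}\label{lin}
\|u\|_{Z(I)}\le C\big(\|u(t_0)\|_{L^2}+\|F\|_{L^1_xL^2_t}+\|G\|_{L^1_tL^2_x}\big).
\end{equation}
A solution with $\|u\|_{S([0,T_+))}<\infty$ scatters forward. This condition is open in $L^2$ and holds for small data. On compact subintervals of the lifespan, the solution depends continuously on the data in $Z$. Higher regularity persists, with continuous dependence in $H^1$. We compute with smooth solutions, and the integrated inequalities extend by density.

We will often use Kato's identity \cite{Kato}
\begin{equation}\label{kato}
\frac d{dt}\int\varphi u^2=\int(\varphi_t+\varphi_{xxx})u^2-\int\varphi_x(3u_x^2-5u^6),
\end{equation}
and the weighted Gagliardo--Nirenberg inequality
\begin{equation}\label{wGN}
\int\varphi f^6\le C\|f\|_{L^2}^4\int\varphi\,(f_x^2+L^{-2}f^2)\qquad\text{if }|\varphi_x|\le\varphi/L .
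\end{equation}

Let $\delta>0$ be small, and let $d(u(t))\le2\delta$ on some interval. Write $\tilde f=\frac12f+yf_y$. Up to a change of sign, the implicit function theorem gives $\lambda(t)$ and $\rho(t)$ such that
\[
v=u-Q_{\lambda,\rho}=\lambda^{-\frac12}\eps(s,y),\qquad y=\frac{x-\rho}\lambda,\qquad\frac{ds}{dt}=\frac1{\lambda^3},
\]
\[
(\eps,y\tilde Q)=(\eps,yQ')=0,\qquad\|\eps\|_{L^2}\le C\,d(u).
\]
Indeed, $(\tilde Q,yQ')=(Q',y\tilde Q)=\|\tilde Q\|_{L^2}^2$, and the two other pairings vanish by parity. If the interval extends to $T_+$, then $s\to+\infty$ as $t\uparrow T_+$, by continuous dependence near $Q$. Set
\[
r_1=\frac{\lambda_s}\lambda,\qquad r_2=\frac{\rho_s}\lambda-1,\qquad b=(\eps,Q),\qquad\cY^2=\int(\eps_y^2+\eps^2)e^{-|y|/8}.
\]
With $\mathcal L=-\pa_y^2+1-15Q^4$ and $\mathcal N=3((Q+\eps)^5-Q^5-5Q^4\eps)$, the equation reads
\begin{equation}\label{eqeps}
\eps_s=(\mathcal L\eps-\mathcal N)_y+r_1(\tilde Q+\tilde\eps)+r_2(Q+\eps)_y .
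\end{equation}
Recall that $\mathcal LQ'=0$, $\mathcal L\tilde Q=-2Q$ and $(Q,\tilde Q)=0$. Testing \eqref{eqeps} against $y\tilde Q$, $yQ'$ and $Q$, we get
\begin{equation}\label{mod}
|r_1|+|r_2|\le C\min(\cY,\delta)+C\delta\cY^2,\qquad|b_s|\le C\cY^2 .
\end{equation}

\begin{proposition}[Solutions close to the solitons]\label{LOC}
There exist $A,\delta,c>0$ such that the following hold.
\begin{enumerate}
\item Virial estimate. For $R>0$, let $\varphi_R=R\tanh\big(\frac{x-\rho}{R+A\lambda}\big)$. There is a function $V_R(t)$ such that
\begin{equation}\label{vir}
\Big|V_R-\int\varphi_Rv^2\Big|\le C\min(\lambda,R)\|\eps\|_{L^2}^2,\qquad
\frac{dV_R}{dt}\le-c\int\pa_x\varphi_R\,\big(v_x^2+\lambda^{-2}v^2\big).
\end{equation}
Moreover,
\begin{equation}\label{int}
\int_{s_1}^{s_2}\cY^2ds\le C\big(\|\eps(s_1)\|_{L^2}^2+\|\eps(s_2)\|_{L^2}^2\big).
\end{equation}
\item Radiation. If $d(u)\le2\delta$ on $[0,T_+)$, then the second case of Theorem \ref{TH1} holds.
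\item Mass of $Q$. If $d(u)\le2\delta$ on $[0,T_+)$ and $M(u)=M(Q)$, then
\begin{equation}\label{rate}
\|\eps(s)\|_{L^2}^2+\int_s^{+\infty}\cY^2\le\frac C{1+s}\qquad(s\ge0).
\end{equation}
If $d(u)\le2\delta$ on $(T_-,T_+)$ and $M(u)=M(Q)$, then $u$ is a soliton.
\end{enumerate}
\end{proposition}

\noindent\emph{Proof of Proposition \ref{LOC}.}
1. We use the coercivity of the virial form, proved in \cite{MMjmpa} (see also \cite{MMR1}): there is $\mu_0>0$ such that for all $f\in H^1$,
\begin{equation}\label{coer}
\int\big(3f_y^2+f^2-15Q^4f^2+60yQ^3Q'f^2\big)\ge\mu_0\|f\|_{H^1}^2-\frac1{\mu_0}\big[(f,y\tilde Q)^2+(f,Q)^2\big].
\end{equation}
Let $B=A+R/\lambda$, $l=R/B\le\min(\lambda,R)$ and $\Theta=B\tanh(y/B)$, so that $\varphi_R=l\Theta$. Let $\cX^2=\int\Theta'(\eps_y^2+\eps^2)$. For $A\ge16$, we have $\cY\le\cX$. By \eqref{eqeps},
\begin{align*}
\frac1l\frac d{ds}\int\varphi_Rv^2={}&-\int\Theta'(3\eps_y^2+\eps^2-15Q^4\eps^2)-60\int\Theta Q^3Q'\eps^2+\int\Theta'''\eps^2\\
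&+2\big(\Theta(r_1\tilde Q+r_2Q'),\eps\big)-\int\Big(\frac ABr_1y+r_2\Big)\Theta'\eps^2+2\int\mathcal N(\Theta\eps)_y .
\end{align*}
We bound the first line by applying \eqref{coer} to $\eps\sqrt{\Theta'}$. By the orthogonality conditions, \eqref{mod} and \eqref{wGN}, the second line is $O((A^{-2}+A\delta)\cX^2)$. Thus, for $A$ large and $\delta$ small,
\[
\frac1l\frac d{ds}\int\varphi_Rv^2\le-\frac{\mu_0}2\cX^2+Kb^2,
\]
where $K$ does not depend on $A$.

To remove $b^2$, consider the odd function $\Gamma=\cosh^{-2}(y/A)\int_0^y\tilde Q$, and let $\mathcal J=(\eps,\Gamma)$. We have
\[
(\tilde Q,\Gamma)=0,\qquad(Q',\Gamma)=O(A^{-2}),\qquad|\mathcal L\Gamma'+2Q|\le CA^{-1}\cosh^{-2}(y/A).
\]
Hence $|\mathcal J_s-2b|\le CA^{-1/2}\cX+C_A\cX^2$ and $|\mathcal J|\le C_A\|\eps\|_{L^2}$. Since $|l_s|\le l|r_1|$, this gives
\[
\frac1l(l\,b\mathcal J)_s\ge b^2-(CA^{-1}+C_A\delta)\cX^2 .
\]
We fix $A$ large, then $\delta$ small, and set $V_R=\int\varphi_Rv^2-Kl\,b\mathcal J$. Then $\frac d{ds}V_R\le-cl\cX^2$, which is \eqref{vir}. Integrating, dividing by $R$ and letting $R\to0$, we get \eqref{int}.

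\medskip
2. By \eqref{mod} and \eqref{int}, $r_1$ and $r_2$ are $O(\delta)$ in $L^2_s+L^1_s$. We have
\[
v_t+v_{xxx}=-3\big(u^5-Q_{\lambda,\rho}^5\big)_x+\lambda^{-\frac72}(r_1\tilde Q+r_2Q')(y)=\pa_x(F_1+F_2)+G_1+G_2 .
\]
Here $|F_1|\le C|v|^5$ and $|F_2|\le CQ_{\lambda,\rho}^4|v|$. The term $G_1$ is $O(\delta)$ in $L^1_tL^2_x$, and $G_2$ contains the parts of $r_1,r_2$ which are $O(\cY)$.

Let $f(s,y)$ be a free Airy wave of mass one, written in the same variables as $\eps$. With $\Theta=A\tanh(y/A)$,
\[
\frac d{ds}\int\Theta f^2\le-\frac12\int\Theta'(f_y^2+f^2)+C(|r_1|+|r_2|)\Big(\int\Theta'f^2\Big)^{\frac12}.
\]
It follows that $\iint\Theta'(f_y^2+f^2)\,dy\,ds\le C$. By duality, for every interval $I$,
\begin{equation}\label{dual}
\Big\|\int_Ie^{t\pa_x^3}(\pa_xF_2+G_2)\,dt\Big\|_{L^2}^2\le C\int_I\cY^2ds .
\end{equation}

We now argue as Christ and Kiselev \cite{CK}. For each $j\ge1$, divide $[0,T_+)$ into $2^j$ intervals of equal $\cY^2ds$ measure. Use the corresponding Whitney decomposition of $\{t'<t\}$ in the Duhamel integral of $\pa_xF_2+G_2$. Generation $j$ consists of at most $2^j$ free waves of norm $C\delta2^{-j/2}$, restricted to disjoint time intervals. Its $S$ norm is at most $C\delta2^{j/5-j/2}$, which is summable in $j$.

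With \eqref{lin}, we obtain $\|v\|_{S([0,t])}\le C\delta+C\|v\|_{S([0,t])}^5$. Hence $\|v\|_{S([0,T_+))}\le C\delta$ by continuity, and $F_1\in L^1_xL^2_t$. By \eqref{lin} and \eqref{dual}, $e^{t\pa_x^3}v(t)$ has a limit $u_+$ in $L^2$ as $t\uparrow T_+$. Since $b\in L^2_s$ and $b_s\in L^1_s$, we have $b\to0$. Thus $M(u_+)=M(u)-M(Q)$.

\medskip
3. In this case $\|\eps\|_{L^2}^2=-2b\to0$. Let $F(s)=\int_s^{+\infty}\cY^2$. By \eqref{int}, $F\le C|b|\le C\cY$, so that $F'\le-cF^2$. By \eqref{mod}, $|b|\le CF$. This proves \eqref{rate}. For the last assertion, let $s_1\to-\infty$ and $s_2\to+\infty$ in \eqref{int}. \fin

If $M(u)=M(Q)$, the relation $\|\eps\|_{L^2}^2=-2b$ and the convexity of $r\mapsto r^6$ also give
\begin{equation}\label{Eup}
E(u)\le\int\big(v_x^2+\lambda^{-2}v^2\big).
\end{equation}

\section{Rigidity of non-scattering solutions}
Let $M_c\in(0,M(Q)]$ be the supremum of the numbers $M$ such that $\|u\|_{S((T_-,T_+))}$ is bounded uniformly over all solutions with $M(u)\le M$. We use the following result.

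\smallskip
\noindent\textbf{Compactness (\cite[Section 5]{KKSV}, \cite{D15})}\quad\textit{Let $u_n$ be solutions with $\limsup M(u_n)\le M_c$, whose $S$ norms for $t\le0$ and for $t\ge0$ both tend to $+\infty$. Then a subsequence of $u_n(0)$ converges in $L^2$ modulo translations and scaling.}

\smallskip
\noindent\emph{Remark.} In \cite{KKSV} this is written for $M_c<M(Q)$. The proof uses two facts about $M_c$. One is its definition. The other is the validity of space-time bounds, up to the mass $2M_c$, for the quintic Schr\"odinger equation which governs the oscillating profiles. By \cite{D15}, these bounds hold below $2\sqrt{6/5}\,M(Q)$. Hence the case $M_c=M(Q)$ is covered.

\medskip
Let $\cK$ be the set of data of mass $M_c$ whose solution has infinite $S$ norm in both time directions. It is nonempty, closed, invariant by the flow and the symmetries, and compact modulo translations and scaling.

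\begin{proposition}[Rigidity]\label{RIG}
We have $M_c=M(Q)$ and $\cK=\{\pm Q_{\lambda,\rho}\}$.
\end{proposition}

For $f\ne0$, let $X_f$ be the quantile function of the probability measure $f^2dx/M(f)$. Set
\[
\lambda(f)=\int_{1/2}^{3/4}X_f-\int_{1/4}^{1/2}X_f,\qquad\rho(f)=2\int_{1/4}^{3/4}X_f .
\]
These parameters are continuous in $L^2$ and equivariant. Near the solitons, they agree with those of Section 3 up to a bounded factor for $\lambda$ and up to $O(\lambda)$ for $\rho$. We call $f$ normalized if $\lambda(f)=1$ and $\rho(f)=0$.

Consider a solution whose normalized orbit is precompact. Define $t_j$ by $\int_0^{t_j}\lambda(u)^{-3}dt=j$. Let $I_j=[t_j,t_{j+1}]$, $\lambda_j=\lambda(u(t_j))$ and $\rho_j=\rho(u(t_j))$. By compactness and the Cauchy theory, on $I_j$,
\begin{equation}\label{unit}
\lambda(u)\sim\lambda_j,\quad|\rho(u)-\rho_j|\le C\lambda_j,\quad|I_j|\sim\lambda_j^3,\quad\|u\|_{Z(I_j)}\le C,\quad\int_{I_j}\int u^6\le C\lambda_j .
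\end{equation}
On a compact subset of $L^2$, we have $\int f^6\le\frac12\int f_x^2+C$. So on such a set the energy controls the $H^1$ norm. It is also lower semicontinuous there, if we set $E=+\infty$ outside $H^1$.

\subsection{Subexponential variation of the scale}
The next lemma is an additional regularity argument of the type used in \cite{KTV} and \cite{D17}.

\begin{lemma}\label{EXP}
For every $\beta>0$, there is $C_\beta$ such that $\lambda_j/\lambda_i\le C_\beta e^{\beta|j-i|}$ for all solutions in $\cK$.
\end{lemma}

\noindent\emph{Proof of Lemma \ref{EXP}.} Assume the contrary. Up to time reversal, there are solutions for which $\log\lambda_j-\beta j$ has arbitrarily large increase over some interval of indices. We normalize each of them at its minimum over this interval and pass to the limit. We get a solution $u$ in $\cK$ with $\lambda_j\ge e^{\beta j}$ for all $j\ge0$.

Let $P_{\le\xi}$ be the smooth frequency cutoff equal to $1$ on $[-\xi,\xi]$ and supported in $[-2\xi,2\xi]$. Set
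\[
H(\xi,I)=\|P_{>\xi}u\|_{Z(I)},\qquad\tilde H(\xi,I)=\sum_{i\ge0}2^{-i/4}H(2^{-i}\xi,I).
\]
We have $\|P_{\le\xi}u\|_{L^4_xL^\infty_t}\le C\xi^{1/4}\tilde H$ and $\|P_{>\xi}u\|_{L^\infty_xL^2_t}\le C\xi^{-1}H$. Moreover, $P_{>16\xi}(P_{\le\xi}u)^5=0$ and
\[
|u^5-(P_{\le\xi}u)^5|\le C|P_{>\xi}u|^5+C|P_{\le\xi}u|^4|P_{>\xi}u| .
\]
Thus, by \eqref{lin},
\begin{equation}\label{freq}
H(16\xi,I)\le C\inf_{t\in I}\|P_{>16\xi}u(t)\|_{L^2}+C\tilde H(\xi,I)^4H(\xi,I).
\end{equation}

By compactness, $H(\xi,I_j)\le\kappa(\xi\lambda_j)$, where $\kappa$ is bounded and decreases to $0$ at infinity. For $N$ large, let
\[
a_K=\max_{0\le j<K}H\big(Ne^{-\beta j},[t_j,t_K]\big).
\]
Then $a_1\le\kappa(N)$ and $a_{K+1}\le a_K+\kappa(N)$. Treating separately the first $O(1+i)$ intervals after $t_j$, we get
\[
H\big(2^{-i}Ne^{-\beta j},[t_j,t_K]\big)\le C(1+i)\kappa(2^{-i}N)+Ca_K .
\]
Hence \eqref{freq} gives $a_K\le o(1)+C(a_K+o(1))^5$ as $N\to\infty$, uniformly in $K$. By induction on $K$, $\sup_Ka_K=o(1)$.

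Therefore, on $I=[0,T_+)$, both $H$ and $\tilde H$ tend to $0$ as $\xi\to\infty$. The infimum in \eqref{freq} is zero, since $\lambda_j\to\infty$. It follows that $H(\xi,I)\le C\xi^{-2}$ for large $\xi$, so $u$ is bounded in $H^{3/2}$ on $I$. As $\lambda_j\to\infty$, we get $\|u_x(t_j)\|_{L^2}\to0$, and so $E(u)=0$. By \eqref{GN}, $u$ is a soliton, which contradicts $\lambda_j\to\infty$. \fin

\subsection{Global solutions of finite energy}
Let $u$ be an $H^1$ solution with $0<M(u)\le M(Q)$ and $T_+=+\infty$, whose normalized forward orbit is precompact. By \eqref{unit}, $\lambda(u(t))\le C(1+t)^{1/3}$. Let $\bar\rho(t)$ be the piecewise linear interpolation of the points $(t_j,\rho_j)$.

If $\lambda_j$ is small, the normalized energy $\lambda_j^2E(u)$ is small. Then $u(t_j)$ is close to a soliton, and $\rho_{j+1}>\rho_j$. Thus
\begin{equation}\label{speed}
|\bar\rho'|\le C\lambda^{-2},\qquad\bar\rho'\ge-C .
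\end{equation}

\begin{lemma}[Exterior estimates]\label{EXT}
Fix $\theta\in(0,1)$ and let $\Omega=\{|x-\bar\rho(t)|\ge\theta R\}$. As $R\to\infty$, uniformly for $t\in[0,R]$,
\begin{equation}\label{ext1}
\int_\Omega u^2=o(1),\qquad\int_\Omega u_x^2+\lambda^{-2}\Big(M(Q)-M(u)+\int_\Omega u^2\Big)\le C .
\end{equation}
Moreover,
\begin{equation}\label{ext2}
\int_0^R\int_{\theta R\le|x-\bar\rho|\le R/\theta}u_x^2\,dx\,dt=o(R).
\end{equation}
Finally, let $\varphi$ be smooth and nondecreasing, with $\varphi'$ compactly supported away from $0$. Let $\mathcal E_\varphi(t)=\int\varphi\big(\frac{x-\bar\rho}R\big)(u_x^2-u^6)$. Then
\begin{equation}\label{ext3}
\mathcal E_\varphi(t')\le\mathcal E_\varphi(t)+o(1)\qquad\text{for }0\le t\le t'\le R .
\end{equation}
\end{lemma}

\noindent\emph{Proof of Lemma \ref{EXT}.} The first estimate follows from compactness and $\lambda=o(R)$. Take smooth cutoffs with $\chi_1^2+\chi_2^2=1$, such that $\chi_2=1$ on $\Omega$ and $\chi_2=0$ for $|x-\bar\rho|\le\theta R/2$. The mass on the support of $\chi_2$ is $o(1)$, so that
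\[
\int\chi_2^2u^6\le o(1)\|\chi_2u^2\|_{L^\infty}^2\le o(1)\big(1+\|(\chi_2u)_x\|_{L^2}^2\big).
\]
Hence $E(u)\ge E(\chi_1u)+\frac12\|(\chi_2u)_x\|_{L^2}^2-o(1)$. By \eqref{GN} and $\int(\chi_1u)^6\ge c\lambda^{-2}$,
\[
E(\chi_1u)\ge c\lambda^{-2}\big(M(Q)-M(\chi_1u)\big).
\]
This proves \eqref{ext1}. Applying it with $\theta/2$, we also get $\|u\|_{L^\infty(\Omega)}=o(1)$ and $|\bar\rho'|\int_\Omega u^6=o(1)$.

Now use \eqref{kato} with the weight $\varphi(\frac{x-\bar\rho}R)$. The weighted mass varies by $o(1)$ on $[0,R]$. By \eqref{speed}, all terms other than the one in $u_x^2$ are bounded above by $o(1/R)$. This gives \eqref{ext2}. Finally, by \eqref{laws} and \eqref{speed},
\[
\frac d{dt}\mathcal E_\varphi\le\frac CR\int\varphi'\Big(\frac{x-\bar\rho}R\Big)\big(u_x^2+u^4u_x^2+|\bar\rho'|u^6\big)+\frac C{R^3},
\]
and \eqref{ext3} follows from \eqref{ext2}. \fin

Let $\delta$ be as in Proposition \ref{LOC}. If $M_c<M(Q)$, we decrease $\delta$ so that $d>2\delta$ on $\cK$. We call $I_j$ \emph{exceptional} if $\max_{I_j}d(u)\ge\delta$. By compactness and \eqref{GN}, for solutions in $\cK$,
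\begin{equation}\label{exc}
d(u)\ge c\quad\text{and}\quad\lambda_j^2E(u)\ge c\qquad\text{on exceptional intervals.}
\end{equation}

\begin{lemma}\label{DENS}
Let $u$ be an $H^1$ solution in $\cK$ with $T_+=+\infty$, and let $L>0$. Let $\mathcal T$ be the union of the exceptional intervals with $\lambda_j\le L$. Then $\liminf_{T\to\infty}T^{-1}|\mathcal T\cap[0,T]|=0$.
\end{lemma}

\noindent\emph{Proof of Lemma \ref{DENS}.} Assume that $|\mathcal T\cap[0,T]|\ge4T/K$ for large $T$, where $K\ge4$.

\medskip
\noindent\emph{Step 1.} An interval without loss of energy. Let $R_i=K^i$. By \eqref{ext2}, there are $\theta_i\to0$ and $\tau_i\in[R_i/2,R_i]$ such that
\begin{equation}\label{good}
\int_{\theta_iR_i\le|x-\bar\rho|\le R_i/\theta_i}\big(u_x^2+u^2+u^6\big)(\tau_i)\to0,\qquad\theta_iR_i\to\infty .
\end{equation}
Let $E_i^\pm=\int_{x>\bar\rho\pm R_i}(u_x^2-u^6)(\tau_i)$. These sequences are bounded by \eqref{ext1}. By \eqref{ext3} and \eqref{good}, $E_i^\pm\le E_{i-1}^\pm+o(1)$. Hence both increments $E_i^\pm-E_{i-1}^\pm$ tend to $0$ along a subsequence, to which we restrict.

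Write $R=R_i$ and $I=[\tau_{i-1},\tau_i]$. Then $|\mathcal T\cap I|\ge R/K$. Let $\varphi$ increase from $0$ to $1$, with $\varphi'$ compactly supported in $\pm(0,\infty)$. Comparing with both ends of $I$ by \eqref{ext3}, we get $\mathcal E_\varphi=E_i^\pm+o(1)$ on $I$. Taking differences,
\begin{equation}\label{zone}
\sup_{t\in I}\int_{R/2\le|x-\bar\rho|\le3R}u_x^2=o(1).
\end{equation}
For each $i$, we now replace $u$ by an $H^\infty$ solution of mass less than $\frac\pi2$. We take it so close to $u$ in $C(I,H^1)$ that all previous estimates still hold. We use the notation \eqref{defm}.

\medskip
\noindent\emph{Step 2.} Lower bound. There is $c_1>0$ such that, for $i$ large,
\begin{equation}\label{gain}
\int_{|x-\bar\rho|\le R}u^4z^2\ge c_1\qquad\text{on }\mathcal T\cap I .
\end{equation}
Indeed, by \eqref{exc}, $\lambda\sim1$ and $\|u\|_{H^1}\le C$ on $\mathcal T$. If \eqref{gain} fails, a sequence of translated profiles converges in $L^2$, and weakly in $H^1$, to some $f$ with $d(f)>0$. This limit satisfies $f^3z=0$ on the interval where $0<m<\frac\pi2$. By \eqref{bog}, $m_x=f^2=a\sin2m$ there, for a constant $a>0$. Solving this equation gives $f=\pm Q_{\lambda,\rho}$, a contradiction.

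\medskip
\noindent\emph{Step 3.} Use of the monotonicity formula. Let
\[
n^-=\min_{t\in I}n(t,\bar\rho-2R),\qquad n^+=\max_{t\in I}n(t,\bar\rho+2R).
\]
By \eqref{gain}, $c\le n^+-n^-\le E(u)$. After a rescaling by a bounded factor, which only changes constants, we may assume that $n^+-n^-=M(u)$. Then
\[
D=n-n^--\int_{-\infty}^xu^2
\]
satisfies \eqref{region} for $t\in I$ and $|x-\bar\rho|\le2R$.

On any unit interval, $\sup u^4\le C\int u^2\int(u_x^2+u^2)$. We use the unit interval adjacent to $x$ on the side opposite to $\bar\rho$. By \eqref{zone}, $u^4/\bar m=o(1)$ for $R\le|x-\bar\rho|\le2R$ and $t\in I$. Since $n=\int_{-\infty}^x(u_x^2-u^6)-\frac12hu^4$, Step 1 gives $D=o(1)$ in the same region. At the two ends of $I$, by \eqref{good}, $D=o(1)$ on all of $\{|x-\bar\rho|\le2R\}$ except for an interval of length $o(R)$.

Let $\zeta\ge0$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Fix $\epsilon>0$, and set
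\[
G(t)=\int\zeta\Big(\frac{x-\bar\rho}R\Big)\Phi(m,D)\,dx .
\]
By \eqref{bounds}, $G=o(R)$ at both ends of $I$. By \eqref{mono},
\[
G'\ge c_0\int_{|x-\bar\rho|\le R}u^4z^2-\epsilon-\frac CR\int_{R\le|x-\bar\rho|\le2R}\big(|J|+|\bar\rho'||\Phi|\big)-\frac{C_\epsilon}{R^2}\int z^2 .
\]
In the region $R\le|x-\bar\rho|\le2R$, we have $|\bar\rho'|\bar m\le C$ by \eqref{speed} and \eqref{ext1}. Since $\int z^2=E(u)$, the last two terms are $o(1)$ by \eqref{bounds}. Integrating on $I$ and using \eqref{gain}, we find $cR\le C\epsilon R+o(R)$, with $c,C$ independent of $\epsilon$. This is a contradiction for $\epsilon$ small. \fin

\subsection{Proof of Proposition \ref{RIG}}
Assume that some element of $\cK$ is not a soliton. We will find an $H^1$ solution in $\cK$ with bounded lifespan. This is impossible: by \eqref{GN} its mass is $M(Q)$, so by \cite{MMR2} it equals $S$ up to symmetries, and $S$ is defined on a half-line.

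\medskip
\noindent\emph{Step 1.} A global virial estimate. Let $\lambda_j^*=\lambda_j$ if $I_j$ is exceptional, and $\lambda_j^*=0$ otherwise. Fix $R>0$.

If $I_j$ is not exceptional, we use on $I_j$ the function $V_R$ of Proposition \ref{LOC}, and we set $\mathfrak g_j(R)=\int_{I_j}\int\pa_x\varphi_R\,(v_x^2+\lambda^{-2}v^2)$. If $I_j$ is exceptional, we set
\[
\varphi_R=R\tanh\Big(\frac{x-\rho_j}{R+A\lambda_j}\Big),\qquad V_R=\int\varphi_Ru^2,\qquad\mathfrak g_j(R)=\int_{I_j}\int\pa_x\varphi_R\,u_x^2 .
\]
At the ends of an exceptional interval, the weight changes by $O(\lambda_j)$ in $L^\infty$, and $V_R$ jumps by $O(\lambda_j)$. By \eqref{vir}, \eqref{kato} and \eqref{unit},
\begin{equation}\label{glob}
\sum_{j_1\le j<j_2}\mathfrak g_j(R)\le C\sum_{j_1\le j<j_2}\lambda_j^*+C|V_R(t_{j_1}^+)|+C|V_R(t_{j_2}^-)|,\qquad|V_R|\le CR .
\end{equation}
If $u^n(0)\to u(0)$ in $\cK$ and $R_n\to\infty$, then by \eqref{Eup} and lower semicontinuity,
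\begin{equation}\label{lsc}
E(u)|I_j|\le\liminf_{n\to\infty}\mathfrak g_j^n(R_n).
\end{equation}
We distinguish two cases, according to the ratio $\sum_{\mathcal I}\lambda_j^*/\max_{\mathcal I}\lambda_j^*$. Here the solution ranges over $\cK$, and $\mathcal I$ over the finite intervals of integers containing an exceptional index.

\medskip
\noindent\emph{Step 2.} The ratio is unbounded. Take $u^n$ and $\mathcal I_n$ along which it tends to infinity, and let $R_n=\sum_{\mathcal I_n}\lambda_j^*$. By \eqref{glob}, $\sum_{\mathcal I_n}\mathfrak g_j(R_n)\le CR_n$.

Apply the weak type maximal inequality for the measure with weights $\lambda_j^*$. It gives an exceptional index $j_n$, with measure at least $R_n/4$ on each side of it in $\mathcal I_n$, such that
\[
\sum_{\mathcal I}\mathfrak g_j(R_n)\le C\sum_{\mathcal I}\lambda_j^*\qquad\text{for all intervals }\mathcal I\subset\mathcal I_n\text{ containing }j_n .
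\]
The distance from $j_n$ to the ends of $\mathcal I_n$ tends to infinity, and so does $R_n/\lambda_{j_n}$. We normalize at $t_{j_n}$ and pass to the limit. A limit of exceptional intervals is exceptional. So by \eqref{lsc}, we obtain $u$ in $\cK$, with $I_0$ exceptional, such that
\begin{equation}\label{avg}
E(u)(t_{j_2}-t_{j_1})\le C\sum_{j_1\le j<j_2}\lambda_j^*\qquad\text{for all }j_1\le0<j_2 .
\end{equation}
Thus $u\in H^1$ and $E(u)>0$.

Suppose that $T_+=+\infty$, and take $j_1=0$. The terms with $\lambda_j>L$ contribute at most $CL^{-2}t_{j_2}$ to \eqref{avg}. By \eqref{exc}, the others contribute at most $C|\mathcal T\cap[0,t_{j_2}]|$. Since $t_{j+1}\le Ct_j$ for $j\ge1$, this contradicts Lemma \ref{DENS} for $L$ large. So $T_+$ is finite, and by symmetry $T_-$ is finite.

\medskip
\noindent\emph{Step 3.} The ratio is bounded. Let $\mathcal U$ be the compact set of normalized elements of $\cK$ with $d\ge\delta$. By part 3 of Proposition \ref{LOC}, every solution in $\cK$ other than a soliton meets $\{d>2\delta\}$. So $\mathcal U$ is nonempty. By compactness, a solution starting in $\mathcal U$ meets $\{d>2\delta\}$ within a bounded number of intervals $I_j$, forward or backward.

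We claim that $\sup_j\lambda_j^*<\infty$ for some solution starting in $\mathcal U$. Otherwise, each of them reaches the open set $\{d>2\delta,\ \lambda>2\}$. By compactness, it does so within $N$ intervals, where $N$ is fixed. Iterating, the scale exceeds $2^i$ within $Ni$ intervals, which contradicts Lemma \ref{EXP}.

For this solution, $\sum_j\lambda_j^*<\infty$. Fix $R$. If there are infinitely many exceptional indices $j>0$, then $\lambda_j\to0$ along them, and so $V_R\to0$ along them by compactness. Otherwise, $V_R\to0$ as $t\uparrow T_+$ by \eqref{rate}. The same holds for negative times. Hence \eqref{glob} gives $\sum_j\mathfrak g_j(R)\le C\sum_j\lambda_j^*$ for every $R$. By \eqref{lsc}, $E(u)(T_+-T_-)<\infty$. Since $E(u)>0$, $u$ is an $H^1$ solution with bounded lifespan.

Thus $\cK$ consists of solitons. As it is nonempty, $M_c=M(Q)$. \fin

\section{Proofs of the theorems}
\noindent\emph{Proof of Theorems \ref{TH1} and \ref{TH2}.} By the compactness result and Proposition \ref{RIG}, for every $\alpha^*>0$ there are $\alpha,K>0$ such that, if $\|u_0\|_{L^2}\le\|Q\|_{L^2}+\alpha$,
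\begin{equation}\label{near}
\min\big(\|u\|_{S((T_-,t])},\|u\|_{S([t,T_+))}\big)\ge K\quad\Longrightarrow\quad d(u(t))<\alpha^* .
\end{equation}
For Theorem \ref{TH1}, take $\alpha^*=\delta$. If $u$ does not scatter forward, the condition in \eqref{near} holds for all $t$ close to $T_+$. Part 2 of Proposition \ref{LOC} then gives \eqref{res}.

For Theorem \ref{TH2}, note that $\|u\|_{S((T_-,0])}\ge K$ when $d(u_0)$ is small, by continuous dependence. If $d(u(t_1))\ge\alpha^*$, then \eqref{near} gives $\|u\|_{S([t_1,T_+))}<K$, and $u$ scatters forward. \fin

\noindent\emph{Proof of Theorem \ref{TH3}.} By Proposition \ref{RIG}, a solution of mass $M(Q)$ which is not a soliton scatters in at least one time direction. In particular $S$ scatters as $t\to+\infty$.

Let $u$ be an $H^1$ solution of mass $M(Q)$ which does not scatter forward and is not a soliton, so that $E(u)>0$. By \cite{MMR2}, it suffices to prove that $T_+<\infty$. Assume that $T_+=+\infty$. By \eqref{near} and a time translation, $d(u)\le\delta$ on $[0,+\infty)$. We use the parameters of Section 3. Both \eqref{rate} and Lemma \ref{EXT} apply.

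\medskip
\noindent\emph{Step 1.} Decay on the left. We claim that for all $s_0\ge0$ and $r\ge1$,
\begin{equation}\label{left}
\int_{y<-r}(Q+\eps)^2(s_0,y)\,dy\le Cr^{-4}.
\end{equation}
Using the symmetries, assume that $s_0=0$, $\lambda(0)=1$ and $\rho(0)=0$. The bound \eqref{rate} is preserved. By \eqref{mod} and \eqref{rate}, $\int_s^{2s+1}|r_1|\le C$. Hence $\lambda\le(2+s)^C$, and $X=\int_0^s\lambda$ satisfies $X\ge cs\lambda$. It follows that $\lambda\le C(1+X)^{1-2\theta}$ for some $\theta>0$. Also $\rho\ge\frac34X-1$, because $\int_s^{s+1}(|r_1|+|r_2|)\le C\delta$.

For $r$ large, set
\[
L=(r+X)^{1-\theta}\gg\lambda,\qquad\xi=\frac{x+r-X/2}L,\qquad\varphi=\frac1{1+e^\xi}.
\]
Since $X_t=\lambda^{-2}$, we have $\varphi_t=\lambda^{-2}|\varphi_x|\big(\frac12+\xi\frac{dL}{dX}\big)$. This is at least $\frac14\lambda^{-2}|\varphi_x|$, unless $\xi\le-\frac14(r+X)^\theta$. The soliton is centered at a point where $\xi\ge\frac15(r+X)^\theta$. Thus \eqref{kato}, and \eqref{wGN} applied to $v$, give
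\[
\frac d{dt}\int\varphi u^2\ge-CX_t\exp\big(-c(r+X)^\theta\big).
\]
By \eqref{rate}, $\int\varphi u^2\le o(1)+C\exp(-cr^\theta)$ as $t\to+\infty$. Integrating in time, we obtain \eqref{left}.

Next, apply \eqref{kato} for $s\in[s_0,s_0+1]$, with a fixed weight which vanishes near the soliton and behaves like $|x|^3$ at $-\infty$. By \eqref{left}, for some $r_0$,
\[
\int_{s_0}^{s_0+1}\int_{y<-r_0}y^2(Q+\eps)_y^2\,dy\,ds\le C .
\]
Returning to the original variables and summing over $s_0$, we get
\begin{equation}\label{leftE}
\int_0^R\int_{x<\rho-R}u_x^2\,dx\,dt\le\frac CR\qquad\text{for $R$ large.}
\end{equation}

\noindent\emph{Step 2.} Conclusion. By \eqref{Eup},
\[
E(u)R\le\int_0^R\int v_x^2+\int_0^R\lambda^{-2}\|\eps\|_{L^2}^2\,dt .
\]
For any $\kappa>0$, Young's inequality and \eqref{rate} bound the last term by
\[
\kappa R+C_\kappa\int_0^{+\infty}\|\eps\|_{L^2}^3\,ds\le\kappa R+C'_\kappa .
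\]
So this term is $o(R)$. We have $V_R(0)=o(R)$ by dominated convergence, and $V_R(R)=o(R)$ by \eqref{rate}. By \eqref{vir}, the region $|x-\rho|\le R$ contributes $o(R)$ to $\int_0^R\int v_x^2$.

Outside this region the soliton is negligible. The left part is controlled by \eqref{leftE}. For the right part, \eqref{ext3} with $t=0$ gives $\int_{x>\rho+R}u_x^2=o(1)$ on $[0,R]$. Thus $E(u)R=o(R)$, a contradiction. \fin

\appendix
\section{Appendix: proof of Claim \ref{POS}}
Since $\omega(1+\omega)\theta=2D$, \eqref{omega} gives
\[
\omega^2(1+\omega)^2U=4(1-\alpha_*)D^2+k(\omega^2-1)^2\le3(\omega^2-\alpha_*)+k(\omega^2-1)^2 .
\]
Let $\vartheta=U/3$. We deduce that $\omega\ge\sqrt{\alpha_*}>0.0199$, that $\vartheta\le0.26$ if $\omega\ge1$, and that $\vartheta\le(1+\omega)^{-2}$ if $\omega\le1$. If $\omega\le\frac18$, the relation $U\beta=k\nu^2$ also gives $\beta\ge\beta_*:=1/(8000\omega^2)$.

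For fixed $\omega$, $\mathsf Q$ is affine in $(\vartheta,\beta)$. So it suffices to check the corners of a rectangle containing the admissible values.

\subsection{The case $\omega\ge1$}
Here $\gamma=\mu=0$, and
\[
\mathsf Q-k\mathsf C\ge[1-\vartheta+2\beta,\ 6-2\vartheta-8\beta,\ 10+5\vartheta].
\]
For $\vartheta\in\{0,0.26\}$ and $\beta\in\{0,1\}$, this is at least $0.05(\sigma^2+y^2)$. Since $-1<\nu\le0$, we have $\mathsf C\ge-50(\sigma^2+y^2)$. As $50k=0.02$, the claim follows.

\subsection{The case $\omega\le1$}
By compactness, it is enough to show that $\mathsf Q$ is positive definite at each corner. Write $\mathsf C=[C_1,C_2,C_3]$. Then
\[
C_1\ge-5.1-4\nu,\qquad0\le C_2\le18+15\nu,\qquad C_3\ge12\nu^2+15\nu-27 .
\]
Thus $C_2^2\le24(C_3+50)$, and $C_2^2\le24C_3$ when $\nu\ge7$. Hence
\begin{equation}\label{Cb}
k\mathsf C\ge-\epsilon_1\sigma^2-0.02\,y^2,\qquad\epsilon_1=0.0016\,\omega^{-1}+0.0032\le0.084,
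\end{equation}
and the term in $y^2$ can be dropped when $\omega\le\frac18$.

Expanding, $\mathsf A_0=[a_0,b_0,c_0]$ and $(1+\omega)^2\mathsf A_0+\mathsf A_1=[a_1,b_1,c_1]$, with the exact coefficients
\begin{align*}
a_0&=-0.05+2.4\omega-1.65\omega^2+0.3\omega^3,\\
b_0&=0.9+11.8\omega-8.3\omega^2+1.6\omega^3,\qquad c_0=9.2+1.6\omega-0.8\omega^2,\\
a_1&=-0.0225+1.51\omega+2.975\omega^2+0.15\omega^3-2.5125\omega^4+1.06\omega^5-0.16\omega^6,\\
b_1&=0.98+20.4\omega+5.2\omega^2-6.5\omega^4+1.92\omega^5,\\
c_1&=15.64+17.44\omega+12.24\omega^2+0.64\omega^3-0.96\omega^4 .
\end{align*}
The polynomials $\mathcal D_i=4a_ic_i-b_i^2$ are
\begin{align*}
\mathcal D_0={}&-2.65+66.76\omega-169.5\omega^2+185.8\omega^3-99.45\omega^4+25.6\omega^5-2.56\omega^6,\\
\mathcal D_1={}&-2.368+52.912\omega-136\omega^2+78.632\omega^3-11.41\omega^4+161.64\omega^5\\
&-80.852\omega^6+13.76\omega^7-37.722\omega^8+20.48\omega^9-3.072\omega^{10}.
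\end{align*}
Let $[a,b,c]$ be either $[a_0,b_0,c_0]$ or $(1+\omega)^{-2}[a_1,b_1,c_1]$. These correspond to the two extreme values of $\vartheta$. Set $\Delta=a-b^2/(4c)$, so that
\[
\Delta=\frac{\mathcal D_0}{4c_0}\qquad\text{or}\qquad\Delta=\frac{\mathcal D_1}{4(1+\omega)^2c_1}.
\]
Write $\mathsf B=[B_1,-B_2,0]$, where $B_1=2\omega+0.6\tau^3$ and $B_2=8-3.2\tau^3$. From these formulas,
\[
-0.05\le a\le1,\qquad c\ge9.2,\qquad B_1\ge0.6+0.2\omega,\qquad|b-B_2|\le3.9 .
\]

\noindent\emph{(i) The corners $\beta=1$.} We have
\[
a+B_1-\epsilon_1\ge0.466>\frac{3.9^2}{4\cdot9.18}\ge\frac{(b-B_2)^2}{4(c-0.02)}.
\]

\noindent\emph{(ii) The corners $\beta=0$, for $\frac18\le\omega\le1$.} By \eqref{Cb}, $a\le1$ and $c\ge9.2$, it suffices to prove
\[
\Delta>\epsilon_1+0.0022=0.0016\,\omega^{-1}+0.0054 .
\]
For the first form, this follows from
\[
\mathcal D_0=4+\tau^2(16-7.2\omega)-\tau^4(22.65-15.36\omega+2.56\omega^2)\ge4-16\tau^2(1.42\tau^2-1)_+\ge2.9 .
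\]
For the second form, we need $f>0$, where
\[
f=\mathcal D_1-4(1+\omega)^2c_1\,(0.0016\,\omega^{-1}+0.0054).
\]
The subtracted term is convex, so $f''\le\mathcal D_1''\le-272+472\omega+3233\omega^3$. Direct evaluation gives
\[
\begin{array}{c|cccccccccc}
\omega&0.125&0.3&0.4&0.5&0.55&0.6&0.7&0.8&0.9&1\\ \hline
f>&0.6&2.0&1.2&0.8&1.1&2.1&6.5&15&30&50
\end{array}
\]
Between two consecutive nodes at distance $l$, $f$ is at least the smaller nodal value minus $\frac{l^2}8\sup(f'')_+$. This is positive on each of the nine intervals.

\medskip
\noindent\emph{(iii) The corners $\beta=\beta_*$, for $0.0199\le\omega\le\frac18$.} In this range, $b/(2c)\ge0.031+0.53\omega$ and $4.8+8\omega\le B_2\le6$. Therefore
\[
a+\beta_*B_1-\epsilon_1-\frac{(b-\beta_*B_2)^2}{4c}\ge\Delta+N,\qquad N=\beta_*(0.74+3\omega-\beta_*)-\epsilon_1 .
\]
On this interval, $N$ is decreasing, while $\mathcal D_0$ and $\mathcal D_1$ are increasing. Moreover, $36\le4c_0\le40$ and $62\le4(1+\omega)^2c_1\le92$. Thus, on a subinterval $[\omega_1,\omega_2]$, we can bound $\Delta$ from below by evaluating $\mathcal D_i$ at $\omega_1$, and $N$ by evaluating it at $\omega_2$. We find
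\[
\begin{array}{c|ccccccccc}
\omega_1&0.0199&0.03&0.035&0.04&0.045&0.05&0.055&0.06&0.07\\
\omega_2&0.03&0.035&0.04&0.045&0.05&0.055&0.06&0.07&0.125\\ \hline
10^4\Delta\ge&-386&-221&-143&-75&-42&-9&15&36&75\\
10^4N\ge&394&268&178&114&68&33&8&-25&-72
\end{array}
\]
In each column, $\Delta+N>0$. This completes the proof of Claim \ref{POS}. \fin

\end{document}
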